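\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Dil}{\mathrm{Dil}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ssupp}{sing\,supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\title[The Malgrange--Ehrenpreis theorem on Lie groups]{The Lie groups on which the Malgrange--Ehrenpreis theorem holds}
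\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the connected Lie groups on which every nonzero left-invariant differential operator is locally solvable: they are the abelian groups and the $ax+b$ group. On the latter, every such operator has a global fundamental solution and is surjective on smooth functions and on distributions, and every compatible left-invariant system can be solved. On each connected Lie group other than $\R^n$ and the $ax+b$ group, we construct a left-invariant operator which is locally but not semiglobally solvable. In particular, local solvability does not imply global solvability on the Heisenberg group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Malgrange and Ehrenpreis \cite{Ehr54,Mal56}, a nonzero differential operator with constant coefficients on $\R^n$ has a fundamental solution and is surjective on smooth functions. It is also surjective on distributions, and an overdetermined system can be solved as soon as its compatibility conditions hold (see \cite{Pal70}). Since constant coefficient operators are those commuting with translations, all these statements make sense for left-invariant operators on a Lie group. There they may fail even locally: Lewy's unsolvable operator \cite{Lew57} is a left-invariant complex vector field on the Heisenberg group.

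This leads to two basic questions (see \cite{CR73,Hel75} for early surveys of the subject). On which groups is every nonzero left-invariant operator locally solvable? And on which groups does local solvability of such an operator imply solvability in the large?

For operators of order one, the first question was studied by A.~Cerezo and F.~Rouvi\`ere \cite{CR71}. Lewy's phenomenon occurs for $X+iY$ whenever $X$, $Y$ and $[X,Y]$ are linearly independent. This rules out all non-abelian groups except the groups $\Dil_k=\R_{>0}\ltimes\R^k$ of dilations and translations, for which operators of order one do not decide the matter. To our knowledge, only special classes of operators have been treated on these groups. We refer to \cite{CR72}, and to the work of P.~Ohring \cite{Ohr90}, who gives sufficient conditions for semiglobal solvability on semidirect products of vector groups and verifies them for several classes of order two.

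The second question has a negative answer, for an elementary reason, if the group contains a circle. Its interest lies in groups without compact subgroups, and above all in simply connected nilpotent ones. For operators which are homogeneous under dilations, local solvability gives semiglobal solvability by scaling. The further step to global solvability is a matter of convexity, see \cite{DW79,Bat88}. D.~M\"uller \cite{Mul94}, answering a question of L.~Corwin \cite{Cor83}, showed that global solvability does not give a \emph{tempered} fundamental solution. Without homogeneity, we know of no earlier result deciding the very first step, from local to semiglobal solvability, even on the three-dimensional Heisenberg group.

In this article we answer both questions for all connected Lie groups and for operators of arbitrary order.

\subsection*{The setting}
Let $G$ be a connected real Lie group with identity $e$ and Lie algebra $\g$. We identify the complexified enveloping algebra $U(\g)$ with the algebra of left-invariant differential operators. An operator $P\in U(\g)$ is \emph{solvable on} an open set $\Omega$ if for every $f\in C_c^\infty(\Omega)$ there is $u\in\cD'(\Omega)$ with $Pu=f$. It is
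\begin{itemize}
\item \emph{locally solvable} if it is solvable on some neighbourhood of $e$,
\item \emph{semiglobally solvable} if it is solvable on every relatively compact open set.
\end{itemize}
A \emph{fundamental solution} is a distribution $E\in\cD'(G)$ with $PE=\delta_e$.

Systems are covered by the notion of injectivity. If $\cF$ is an injective $U(\g)$-module, a finite system $\sum_jP_{ij}u_j=f_i$ has a solution in $\cF$ exactly when $\sum_iQ_if_i=0$ for all tuples $(Q_i)$ with $\sum_iQ_iP_{ij}=0$ for every $j$.

We write $\Aff=\Dil_1$ for the $ax+b$ group ($a>0$). It is simply connected and has trivial centre, so it is the only connected non-abelian Lie group of dimension two.

\subsection*{Main results}
The local question has the following answer.

\begin{thm}\label{thm:local}
Every nonzero left-invariant differential operator on a connected Lie group $G$ is locally solvable if and only if $G$ is abelian or $G\cong\Aff$.
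\end{thm}

The global properties either all hold or all fail.

\begin{thm}\label{thm:global}
For a connected Lie group $G$, and for $\cF=C^\infty(G)$ or $\cF=\cD'(G)$, the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $G\cong\R^n$ for some $n$, or $G\cong\Aff$;
\item every nonzero $P\in U(\g)$ has a fundamental solution;
\item every nonzero $P\in U(\g)$ is surjective on $\cF$;
\item $\cF$ is an injective $U(\g)$-module;
\item every locally solvable $P\in U(\g)$ is semiglobally solvable.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:aff} gives a more precise statement for $\Aff$. The counterexamples to (e) are explicit, and in the nilpotent case there is a very short one.

\begin{thm}[see Proposition~\ref{prop:heis} for the sharp form]\label{thm:heis}
Let $G$ be a connected non-abelian nilpotent Lie group, and let $X,Y,T=[X,Y]$ span a Heisenberg subalgebra of $\g$. Then
\[
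X\big((X+iY)^2+T^2\big)
\]
is locally solvable but not semiglobally solvable.
\end{thm}

Two observations drive the proofs. On $\Aff$, a partial Fourier transform turns $P$ into a family of ordinary differential operators, all of which are rescalings of a \emph{single} operator with polynomial coefficients. High frequencies are therefore governed by the exponents of this operator at infinity. Along logarithmic curves each exponential is eventually growing or decaying, and this tells us from which side to integrate it.

On the other groups we use operators $Q=LA$, where $A$ is a real vector field and $L$ has approximate solutions concentrated at points. The primitive of one such peak along $A$ does not return to zero, so $Q$ has no approximate solutions of small support. The primitive of the difference of two peaks does return to zero, and $L$ is chosen so that two peaks can only cancel at a definite distance from each other.

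Several of our tools are classical. Approximate solutions as an obstruction to solvability are due to H\"ormander \cite{Hor63}. Logarithmic contours and the convexity arguments come from the constant coefficient theory \cite{Mal56,Hor83}. A reduction to operators in fewer variables is also the basis of \cite{Ohr90}. Finally, the local model for our examples, the operator $X(X+iY)$ on the Heisenberg group, belongs to the theory of second order operators with complex coefficients, for which see \cite{MPR99,Mul99}.

\subsection*{Outlook}
Our results classify groups. They do not say which individual operators are semiglobally solvable when (e) fails. Theorem~\ref{thm:heis} shows that such a criterion must take into account the interaction of distant points on a bicharacteristic, and it would be interesting to find one for the Heisenberg group. We also leave open whether, on a simply connected nilpotent group, surjectivity of a given operator on smooth functions implies the existence of a fundamental solution.

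\subsection*{Structure of the article}
Section~\ref{sec:prelim} recalls two criteria for solvability and reduces the negative results to dimension three. Section~\ref{sec:aff} treats the $ax+b$ group, and Section~\ref{sec:three}, which is independent of it, the three-dimensional groups. Theorems~\ref{thm:local} and~\ref{thm:global} are deduced in Section~\ref{sec:class}. Section~\ref{sec:examples} works out two examples and proves Theorem~\ref{thm:heis}.

\section{Solvability and quasimodes}\label{sec:prelim}

We first collect some general facts. Throughout, $Xf(g)=\frac{d}{ds}f(g\exp sX)|_{s=0}$ for $X\in\g$. Integrals, distributions and the $L^2$-norm $\|\cdot\|$ refer to a right Haar measure. The transpose $P\mapsto P^t$ is then the anti-automorphism of $U(\g)$ with $X^t=-X$ for $X\in\g$.

\subsection{Two criteria}

\begin{defi}
A family $(\varphi_\lambda)_{\lambda\ge1}$ of smooth functions supported in a compact set $K$ is \emph{moderate} if each of its $C^k$-norms is $O(\lambda^N)$ for some $N=N(k)$, and \emph{negligible} if each of them is $O(\lambda^{-N})$ for all $N$. It is a \emph{quasimode} of $Q\in U(\g)$ in $K$ if it is moderate and not negligible, while $(Q\varphi_\lambda)$ is negligible.

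We say that $Q$ is \emph{bounded below} on an open set $\Omega$ if $\|\varphi\|\le C\|Q\varphi\|$ for all $\varphi\in C_c^\infty(\Omega)$.
\end{defi}

\begin{lemma}\label{lem:criteria}
Let $Q\in U(\g)$.
\begin{enumerate}[\upshape(1)]
\item If $Q$ is bounded below on $\Omega$, then $Q^t$ is solvable on $\Omega$.
\item If $Q$ has a quasimode in $K$, then $Q^t$ is not solvable on any open set containing $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functional $Q\varphi\mapsto\int f\varphi$ is $L^2$-continuous, so it is given by some $u\in L^2(\Omega)$. This means that $Q^tu=f$.

(2) Suppose that $Q^t$ is solvable near $K$. Then there are $C$ and $N$ such that
\[
\Big|\int f\varphi\Big|\le C\|f\|_{C^N}\|Q\varphi\|_{C^N}
\]
for all smooth $f,\varphi$ supported in $K$. This is \cite[Lemma~6.1.2]{Hor63}, a consequence of the Banach--Steinhaus theorem which holds on any manifold. Taking $\varphi=\varphi_\lambda$ and $f=\overline{\varphi_\lambda}$, we get $\|\varphi_\lambda\|=O(\lambda^{-M})$ for all $M$. Since the family is moderate, the inequality $\|\varphi\|_{H^s}^2\le C\|\varphi\|\,\|\varphi\|_{H^{2s}}$ and Sobolev's embedding show that it is negligible, a contradiction.
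\end{proof}

\subsection{Reduction to dimension three}

Both criteria pass from a subgroup to the whole group.

\begin{lemma}\label{lem:subgroup}
Let $H\subset G$ be a connected Lie subgroup, not necessarily closed, with Lie algebra $\h$, and let $Q\in U(\h)$. If $Q$ is bounded below near $e$ in $H$, the same is true in $G$. If $Q$ has a quasimode on $H$ in a compact set $K$, then it has one on $G$ in every neighbourhood of $K$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be a complement of $\h$ in $\g$. The map $\mathfrak m\times H\to G$, $(Z,h)\mapsto\exp(Z)h$, intertwines the action of $Q$ on the second factor with its action on $G$. Along $\{0\}\times H$ it is injective and has invertible differential. Hence, for every relatively compact open $W\subset H$, it is an open embedding of $V\times W$ for a small ball $V$ around $0$, and the Haar measure is comparable there to the product measure. We obtain the first claim by integrating the estimate over $V$, and the second by multiplying the quasimode by a fixed nonzero function in $C_c^\infty(V)$.
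\end{proof}

For a real $2\times2$ matrix $D$, let $\mathfrak s_D$ be the Lie algebra with basis $A,B_1,B_2$ and relations
\[
[B_1,B_2]=0,\qquad [A,B_j]=D_{j1}B_1+D_{j2}B_2 .
\]

\begin{lemma}\label{lem:subalgebra}
A non-abelian real Lie algebra $\g$ of dimension at least three contains $\mathfrak{sl}_2(\R)$, $\mathfrak{su}(2)$, or some $\mathfrak s_D$ with $D\ne0$.
\end{lemma}

\begin{proof}
If $\g$ is not solvable, a Levi subalgebra contains $\mathfrak{su}(2)$ or $\mathfrak{sl}_2(\R)$, according as it is compact or not. Let $\g$ be solvable, and let $\h$ be minimal among its non-abelian subalgebras of dimension at least three.

We claim that $\h$ has an abelian ideal $\mathfrak n$ of codimension one. If $\dim\h\ge4$, any hyperplane containing $[\h,\h]$ is one, by minimality. If $\dim\h=3$, then $[\h,\h]$ is nilpotent of dimension one or two. In dimension two we take $\mathfrak n=[\h,\h]$. In dimension one we take a plane containing $[\h,\h]$ inside its centraliser, which has codimension at most one.

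Write $\h=\R A\oplus\mathfrak n$. It remains to find an $\ad A$-invariant plane in $\mathfrak n$ on which $\ad A\ne0$. A non-real eigenvalue provides one. If all eigenvalues are real and one is nonzero, we triangularise $\ad A$ starting with a corresponding eigenvector. If $\ad A$ is nilpotent, we take the span of $w$ and $[A,w]$, where $[A,w]\neq0$ and $[A,[A,w]]=0$.
\end{proof}

\section{The $ax+b$ group}\label{sec:aff}

We realise $\Aff$ as the half-plane $\{(x,y)\mid y>0\}$ with product $(x,y)(x',y')=(x+yx',yy')$, so that $e=(0,1)$. Left translations are Euclidean dilations followed by translations. The Lie algebra is spanned by $A=y\partial_y$ and $B=y\partial_x$, with $[A,B]=B$, and $dx\,dy/y$ is a right Haar measure. Convexity and half-planes are understood in the Euclidean sense. Our aim in this section is the following result.

\begin{thm}\label{thm:aff}
Let $P$ be a nonzero left-invariant operator on $\Aff$, and let $\Omega\subset\Aff$ be open and convex.
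\begin{enumerate}[\upshape(1)]
\item For every closed half-plane bounded by a non-horizontal line through $e$, the operator $P$ has a fundamental solution with singular support in this half-plane.
\item $P$ is surjective on $C^\infty(\Omega)$ and on $\cD'(\Omega)$.
\item The $U(\g)$-modules $C^\infty(\Omega)$ and $\cD'(\Omega)$ are injective.
\end{enumerate}
\end{thm}

\subsection{The associated ordinary differential equation}

Since $B^j=y^j\partial_x^j$ and $A(A-1)\cdots(A-k+1)=y^k\partial_y^k$, we can write $P=\sum c_{jk}\,y^{j+k}\partial_x^j\partial_y^k$ with constants $c_{jk}$. Put $a_k(z)=\sum_jc_{jk}i^jz^{j+k}$, and let $m$ be maximal with $a_m\ne0$. For $\lambda\in\C\setminus\{0\}$ we have
\[
P\big(e^{i\lambda x}f(y)\big)=e^{i\lambda x}P_\lambda f(y),\qquad P_\lambda=\sum_{k=0}^m a_k(\lambda y)\lambda^{-k}\partial_y^k .
\]
Statements (1) and (2) for $PA$ imply those for $P$, so we may assume that $m\ge1$.

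A function $F(\lambda y)$ is annihilated by $P_\lambda$ exactly when $\sum_ka_k(z)F^{(k)}(z)=0$. This equation does not involve $\lambda$. We write it as a system
\begin{equation}\label{eq:system}
V'=\mathsf M(z)V,\qquad V=(F,F',\dots,F^{(m-1)})^{\mathsf T}.
\end{equation}
Its solutions satisfy $V^{(k)}=\mathsf M_kV$ for rational matrices $\mathsf M_k$ whose poles are zeros of $a_m$. Fix $\rho\ge2$ such that $a_m$ has no zero in $|z|\ge\rho$, and let
\[
Z=\{z\in\C\mid |z|>\rho,\ \im z>0\},
\]
which is simply connected.

We use the Hukuhara--Turrittin theorem (see \cite[\S19]{Was65} or \cite[Chapters~3 and~7]{PS03}). It states that near infinity, in a small sector around any given direction, \eqref{eq:system} has a fundamental matrix $\Theta(z)z^{\Lambda}\diag(e^{q_1(z)},\dots,e^{q_m(z)})$. Here the \emph{exponents} $q_j$ are polynomials in some root $z^{1/p}$, the matrix $\Lambda$ is constant, and $\Theta$ is asymptotic to an element of $\mathrm{GL}_m(\C((z^{-1/p})))$. For the positive and the negative real direction, we thus have fundamental matrices
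\begin{equation}\label{eq:HT}
\Phi_\pm(z)=\Psi_\pm(z)\diag\big(e^{q^\pm_j(z)}\big)
\end{equation}
such that $\Psi_\pm$ and $\Psi_\pm^{-1}$ grow at most polynomially in a sector around $\pm\R_{>0}$. We continue $\Phi_\pm$ analytically to $Z$.

\subsection{Exponents along logarithmic curves}

The following lemma sorts the exponentials into growing and decaying ones. The point is that the outcome does not depend on $M$.

\begin{lemma}\label{lem:sign}
Let $q$ be a polynomial in a branch of $z^{1/p}$ near $\pm\R_{>0}$. There is a sign $\sigma(q)$ such that, for every $M\ge1$ and all sufficiently large $r$,
\[
\sigma(q)\re\big(zq'(z)\big)\ge0\qquad\text{for } z=\pm r+is,\quad M^{-1}\log r\le s\le M\log r.
\]
\end{lemma}

\begin{proof}
Write $zq'(z)=u(\zeta)+iw(\zeta)$, where $\zeta=\pm z=r\pm is$ and $u,w$ are real linear combinations of positive powers of $\zeta$. For $\gamma>0$ we have, uniformly in the given range of $s$,
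\[
\re\zeta^\gamma=r^\gamma(1+o(1)),\qquad \im\zeta^\gamma=\pm\gamma r^{\gamma-1}s\,(1+o(1)).
\]
If $c\zeta^\alpha$ and $c'\zeta^\beta$ are the leading terms of $u$ and $w$, it follows that
\[
\re\big(zq'(z)\big)=c\,r^\alpha(1+o(1))\mp c'\beta\, r^{\beta-1}s\,(1+o(1)),
\]
where a term is omitted if $u$ or $w$ vanishes. If both are present, the first dominates when $\alpha>\beta-1$ and the second when $\alpha\le\beta-1$, because $s$ is comparable to $\log r$.
\end{proof}

Let $\Pi_\pm$ be the diagonal projection onto the coordinates $j$ with $\sigma(q_j^\pm)=-1$. For $\lambda\in Z$ and $y>\rho/|\lambda|$ we define
\begin{align*}
g^0_\lambda(y)&=\mathbf 1_{y>1}\,\frac{\lambda}{a_m(\lambda)}\big[\Phi_\pm(\lambda y)\Phi_\pm(\lambda)^{-1}\big]_{1m},\\
g^\pm_\lambda(y)&=g^0_\lambda(y)-\frac{\lambda}{a_m(\lambda)}\big[\Phi_\pm(\lambda y)(1-\Pi_\pm)\Phi_\pm(\lambda)^{-1}\big]_{1m}.
\end{align*}
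The function $g^0$ does not depend on the choice of sign. All three functions are holomorphic in $\lambda$ and smooth in $y$ on either side of $y=1$, and the differences $g^\pm-g^0$ are smooth across $y=1$.

\begin{lemma}\label{lem:green}
These functions have the following properties.
\begin{enumerate}[\upshape(1)]
\item For $g\in\{g^0,g^+,g^-\}$ we have $P_\lambda g_\lambda=\delta(y-1)$. The jump of $\partial_y^kg_\lambda$ at $y=1$ is a rational function $r_k(\lambda)$, the same in all three cases, without poles in $|\lambda|\ge\rho$.
\item For every $k$ there is $N_k$ such that, for every $M\ge1$,
\[
|\partial_y^kg^\pm_\lambda(y)|\le C_{k,M}|\lambda|^{N_k}
\]
whenever $y\in[M^{-1},M]\setminus\{1\}$ and $\lambda=\mu+it\log|\mu|$, with $1\le t\le M$ and $\pm\mu$ large in terms of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
On either side of $y=1$, the function $g_\lambda$ is the first component of a vector $V_\lambda(y)$ which solves \eqref{eq:system} as a function of $\lambda y$. Hence $\partial_y^kg_\lambda$ is the first component of $\lambda^k\mathsf M_k(\lambda y)V_\lambda(y)$. At $y=1$ only the last component of $V_\lambda$ jumps, namely by $\lambda/a_m(\lambda)$. This gives the claim about $r_k$. It also shows that $r_k=0$ for $k<m-1$ and $r_{m-1}=\lambda^m/a_m(\lambda)$, whence $P_\lambda g_\lambda=\delta(y-1)$.

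For $g^\pm$ and $y>1$, the vector $V_\lambda(y)$ is by \eqref{eq:HT} the last column of
\[
\frac{\lambda}{a_m(\lambda)}\,\Psi_\pm(\lambda y)\,\diag\big(e^{q_j^\pm(\lambda y)-q_j^\pm(\lambda)}\big)\,\Pi_\pm\,\Psi_\pm(\lambda)^{-1}.
\]
For $y<1$ the same holds with $\Pi_\pm-1$ in place of $\Pi_\pm$. Now
\[
\re\big(q(\lambda y)-q(\lambda)\big)=\int_1^y\re\big(\lambda u\,q'(\lambda u)\big)\frac{du}{u},
\]
and Lemma~\ref{lem:sign}, with $2M^2$ in place of $M$, applies to the points $\lambda u$. By the choice of $\Pi_\pm$, every exponential which survives the projection has modulus at most one. All other factors are bounded by powers of $|\lambda|$ whose exponents do not depend on $M$.
\end{proof}

\subsection{Fundamental solutions on half-planes}

For $R>\rho$, let $W_R=\{y>\rho/R\}$. Let $\Gamma_R$ be the contour, oriented from left to right, which consists of the two \emph{tails} $\{\mu+i\log|\mu|\mid\pm\mu\ge R\}$ and of the circular arc with centre $0$ joining them in the upper half-plane. We set $g_\lambda=g^\pm_\lambda$ on the tails and $g_\lambda=g_\lambda^0$ on the arc. For $\varphi\in C_c^\infty(W_R)$, define
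\[
\langle E_R,\varphi\rangle=\frac1{2\pi}\int_{\Gamma_R}\int g_\lambda(y)\,\widehat\varphi(\lambda,y)\,\frac{dy}{y}\,d\lambda,\qquad \widehat\varphi(\lambda,y)=\int e^{i\lambda x}\varphi(x,y)\,dx .
\]
For $\varphi$ supported in a fixed compact set and for every $k$, we have
\[
|\widehat\varphi(\lambda,y)|\le C_k\|\varphi\|_{C^k}(1+|\lambda|)^{-k}e^{c|\im\lambda|}.
\]
Thus $\widehat\varphi$ decreases rapidly in every region $|\im\lambda|\le t\log|\re\lambda|$, and $E_R$ is a distribution by Lemma~\ref{lem:green}.

\begin{prop}\label{prop:ER}
We have $PE_R=\delta_e$ on $W_R$. For $R'>R$, the difference $E_R-E_{R'}$ is smooth on $W_R$. Moreover, $E_R$ is smooth where $x>0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:green}(1), Cauchy's theorem and Fourier inversion,
\[
\langle E_R,P^t\varphi\rangle=\frac1{2\pi}\int_{\Gamma_R}\widehat\varphi(\lambda,1)\,d\lambda=\frac1{2\pi}\int_\R\widehat\varphi(\lambda,1)\,d\lambda=\varphi(e).
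\]

The difference $E_R-E_{R'}$ is an integral of $e^{i\lambda x}g_\lambda(y)/2\pi$ over a closed curve made of two arcs and two bounded pieces of the tails. Replacing $g^\pm$ by $g^0$ on these pieces changes it by a smooth function. After this change the integral vanishes by Cauchy's theorem.

For the last claim, fix $x_0>0$ and $k\ge0$. For $t\ge1$, let $\Gamma_R^t$ be obtained from $\Gamma_R$ by moving the tails to $\{\mu+it\log|\mu|\mid \pm\mu\geq R\}$ and joining them to the arc by vertical segments. We use $g^\pm$ on the new tails and on the segments. By Cauchy's theorem and Lemma~\ref{lem:green}(2), this does not change $E_R$. On the new tails, $|e^{i\lambda x}|\le|\mu|^{-tx_0}$ for $x>x_0$. The numbers $N_l$ do not depend on $t$, so for large $t$ the integral
\[
\frac1{2\pi}\int_{\Gamma_R^t}e^{i\lambda x}g_\lambda(y)\,d\lambda
\]
defines a $C^k$-function on each of the subsets $\{x>x_0,\ y\ge1\}$ and $\{x>x_0,\ y\le1\}$ of $W_R$. For $l\le k$, the jump of its $l$-th derivative in $y$ is $\frac1{2\pi}\int_{\Gamma_R^t}e^{i\lambda x}r_l(\lambda)\,d\lambda$. The function $r_l$ has no pole above the contour. On the part of a large circle $|\lambda|=r$ lying above the contour, we have $\im\lambda\ge t\log(r/2)$. For large $t$ we can therefore close the contour upwards, and the jump vanishes. Hence $E_R$ is of class $C^k$ for $x>x_0$.
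\end{proof}

\subsection{Global fundamental solutions and surjectivity}

We use the convolution $f*E=\int f(h)E(h^{-1}\,\cdot\,)\,d_lh$ of $f\in\cE'$ and $E\in\cD'$, where $d_lh=dx\,dy/y^2$ is the left Haar measure. It is smooth if one factor is smooth, and it satisfies
\[
P(f*E)=f*PE,\qquad f*\delta_e=f,\qquad\ssupp(f*E)\subset\supp f\cdot\ssupp E .
\]
If $f\in C_c^\infty(\Aff)$ and $K$ is compact, then $f*E_R$ is defined and smooth near $K$ for large $R$. So \emph{for smooth $f$, the equation $Pu=f$ has a smooth solution near any compact set}.

\begin{lemma}\label{lem:convex}
For $v\in\cE'(\Aff)$, the support of $v$ lies in the convex hull of the support of $P^tv$. In particular, $P^t$ is injective on $\cE'(\Aff)$.
\end{lemma}

\begin{proof}
The principal symbol of $P^t$ is a power of $y$ times a polynomial with constant coefficients. Hence a dense set of real linear forms $\ell$ have everywhere non-characteristic level lines. Let $v\neq 0$. By Holmgren's theorem \cite[Theorem~8.6.5]{Hor83}, a point where such a form attains its maximum on $\supp v$ belongs to $\supp P^tv$. Thus $\max_{\supp v}\ell\le\max_{\supp P^tv}\ell$ for a dense set of forms, and so for all of them.
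\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aff}, parts \textup{(1)} and \textup{(2)}]
\emph{Smooth functions.} Since $C^\infty(\Omega)$ is a separable Fr\'echet space and $P^t$ is injective on its dual, it suffices to show that $P^t\cE'(\Omega)$ is weakly sequentially closed (see \cite[Chapter~37]{Tre67}). Suppose that $P^tv_j\to w$. The supports of the $P^tv_j$ lie in a fixed compact subset of $\Omega$. By Lemma~\ref{lem:convex}, those of the $v_j$ lie in a fixed compact set $K\subset\Omega$. Given $f\in C^\infty(\Omega)$, choose $u\in C^\infty(\Omega)$ with $Pu=f$ near $K$. Then $\langle v_j,f\rangle=\langle P^tv_j,u\rangle$ converges. By the Banach--Steinhaus theorem, $v_j$ converges weakly to some $v\in\cE'(\Omega)$, and $P^tv=w$.

\emph{Fundamental solutions.} Take $R_n\to\infty$ and a locally finite partition of unity $(\chi_n)$ subordinate to the cover $(W_{R_n})$. Put $E'=\sum\chi_nE_{R_n}$. By Proposition~\ref{prop:ER}, $E'-E_R$ is smooth on $W_R$ for every $R$. Hence $PE'-\delta_e$ is smooth, and $E'$ is smooth for $x>0$. Subtracting a smooth solution of $Pu=PE'-\delta_e$, we obtain a fundamental solution with singular support in $\{x\le0\}$. This holds for every $P\neq 0$. The maps $(x,y)\mapsto(\pm x+c(1-y),y)$ with $c\in\R$ are automorphisms of $\Aff$ and permute the half-planes in (1) transitively, so (1) follows.

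\emph{Distributions.} Exhaust $\Omega$ by compact convex sets $K_n$, $n\geq 1$, each in the interior of the next. Write $f\in\cD'(\Omega)$ as $\sum f_j$, where the $f_j$ are supported in a locally finite family of closed discs $\Delta_j\subset\Omega$. The finitely many terms with $\Delta_j\cap K_2\ne\emptyset$ lie in the range of $P$ by (1), so we discard them. For the others, let $n(j)\ge2$ be maximal with $\Delta_j\cap K_{n(j)}=\emptyset$. Each value of $n(j)$ occurs only finitely often.

Choose a linear form $\ell_j$, not a multiple of $y$, with $\min_{\Delta_j}\ell_j>\max_{K_{n(j)}}\ell_j$. Let $E_j$ be a fundamental solution with singular support in $\{\ell_j\ge\ell_j(e)\}$. Left translation by $h$ maps this set to $\{\ell_j\ge\ell_j(h)\}$, so $u_j=f_j*E_j$ is smooth near $K_{n(j)}$. Let $\psi_j$ be smooth, supported in $K_{n(j)}$ and equal to one on $K_{n(j)-1}$. The sum $u=\sum(1-\psi_j)u_j$ is locally finite on $\Omega$, and
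\[
f-Pu=\sum_jP(\psi_ju_j).
\]
The $j$-th term is smooth, and in the interior of $K_{n(j)-1}$ it equals $f_j$, which vanishes there. So $f-Pu$ is smooth, and therefore lies in the range of $P$.
\end{proof}

\subsection{Systems}

In dimension two, the passage from one equation to systems only needs a little homological algebra.

\begin{proof}[Proof of Theorem~\ref{thm:aff}, part \textup{(3)}]
Let $U=U(\g)$ and let $\cF$ be one of the two modules. By Baer's criterion, we must show that $\Ext^1_U(M,\cF)=0$ for finitely generated $M$. We use two standard facts (see \cite[Chapter~2]{Bjo79}): $U$ is Noetherian of global dimension two, and the characteristic variety of the right module $N_i=\Ext^i_U(M,U)$ has codimension at least $i$ in $\C^2$. Thus $N_1$ is a torsion module and $N_2$ is finite-dimensional.

Take a resolution $0\to F_2\to F_1\to F_0\to M\to0$ by finitely generated projective modules. Put $F_i^*=\Hom_U(F_i,U)$ and $J=\ker(F_1^*\to F_2^*)$. Then $\Hom_U(F_i,\cF)=F_i^*\otimes_U\cF$, and
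\[
\frac{\ker(F_1^*\otimes\cF\to F_2^*\otimes\cF)}{\text{image of }J\otimes\cF}=\Tor_1^U(N_2,\cF),\qquad \frac{J\otimes\cF}{\text{image of }F_0^*\otimes\cF}=N_1\otimes_U\cF .
\]
It suffices to show that both spaces vanish. The second does, since $N_1$ is torsion and $\cF$ is divisible by (2).

By Lie's theorem, $N_2$ has a filtration with quotients $\C_\alpha=U/((A-\alpha)U+BU)$, $\alpha\in\C$. Since $(A-\alpha)B=B(A-\alpha+1)$, we have a complex of right modules $0\to U\to U^2\to U\to\C_\alpha\to0$ with maps
\[
w\mapsto\big(Bw,-(A-\alpha+1)w\big),\qquad(u,v)\mapsto(A-\alpha)u+Bv .
\]
It is exact, because its associated graded is a Koszul complex. Let $u,v\in\cF$ satisfy $(A-\alpha)u+Bv=0$, and choose $w\in\cF$ with $Bw=u$. Then $h=v+(A-\alpha+1)w$ satisfies $Bh=0$, so it depends only on $y$, as $\Omega$ is convex. Solve $(A-\alpha+1)w_0=h$ with $w_0$ depending only on $y$. Then $(u,v)$ is the image of $w-w_0$. Hence $\Tor_1^U(\C_\alpha,\cF)=0$ for all $\alpha$, and so $\Tor_1^U(N_2,\cF)=0$.
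\end{proof}

\section{Three-dimensional groups}\label{sec:three}

We now construct the counterexamples for the Lie algebras of Lemma~\ref{lem:subalgebra}.

\subsection{An estimate in one variable}

The constants in the next lemma do not depend on $b$, and this will make it applicable at all frequencies at once.

\begin{lemma}\label{lem:ode}
Let $I$ be a bounded open interval, $b\colon I\to\R$ a smooth function and $f\in C_c^\infty(I)$.
\begin{enumerate}[\upshape(1)]
\item If $b$ has no zero, then $\|f\|\le|I|\,\|(\partial+b)f\|$.
\item If $b$ has at most one zero, then $\|f\|\le2|I|^2\,\|(\partial+b)\partial f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in C_c^\infty(I)$, $h=w'+bw$ and $c\in I$ we have
\begin{equation}\label{eq:duhamel}
w(a)=w(c)\,e^{-\int_c^ab}+\int_c^ae^{-\int_s^ab}\,h(s)\,ds .
\end{equation}
Suppose that $b\ge0$ to the left of $a$, or that $b\le0$ to the right of $a$. Taking $c$ close to the corresponding endpoint gives $|w(a)|\le\|h\|_{L^1}$. With $w=f$, this proves (1).

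For (2), let $w=f'$. The bound just obtained holds for all $a$, unless $b$ is negative to the left of its zero and positive to the right. In that case, take $c$ to be this zero. Then \eqref{eq:duhamel} reads $w=w(c)k+w_1$ with $k>0$ and $|w_1|\le\|h\|_{L^1}$. Since $\int w=0$, we get $|w(c)|\int k\le|I|\,\|h\|_{L^1}$. In all cases $\sup|f|\le\|w\|_{L^1}\le2|I|\,\|h\|_{L^1}$, and (2) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The solvable case}

Let $S_D$ be the simply connected group with Lie algebra $\mathfrak s_D$, where $D\ne0$. We use the coordinates $(a,v)\mapsto\exp(v_1B_1+v_2B_2)\exp(aA)$, in which
\[
A=\partial_a,\qquad B_j=\sum_k(e^{aD})_{jk}\,\partial_{v_k},
\]
and $da\,dv$ is a right Haar measure. Given real polynomials $n,d$ on $\R^2$, we put $b=n/d$ and
\begin{equation}\label{eq:L}
L=d(-iB_1,-iB_2)\,A+n(-iB_1,-iB_2).
\end{equation}
Wherever $d(e^{aD}\eta)\ne0$, we then have
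\begin{equation}\label{eq:Lfourier}
L\big(e^{i\eta\cdot v}f(a)\big)=e^{i\eta\cdot v}\,d(e^{aD}\eta)\big(\partial_a+b(e^{aD}\eta)\big)f(a).
\end{equation}

\begin{lemma}\label{lem:choice}
After rescaling $A$, we can choose $n$, $d\in\{\eta_1^2+\eta_2^2,\ \eta_2^5\}$ and $\kappa\in\{1,2\}$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item We have $|d(e^{aD}\eta)|\ge c\,|d(\eta)|$ with $c>0$, locally uniformly in $a$. There is $\varepsilon>0$ such that, whenever $d(\eta)\ne0$, the zeros of $a\mapsto b(e^{aD}\eta)$ are at least $\varepsilon$ apart.
\item The dilations $\tau_\lambda(\eta)=(\lambda^\kappa\eta_1,\lambda\eta_2)$ commute with $D$, and $b\circ\tau_\lambda=\lambda b$.
\item There is $\eta^0$ with $d(\eta^0)\ne0$ such that $a\mapsto b(e^{aD}\eta^0)$ vanishes with positive derivative at two points $a_1=0$ and $a_2>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $D$ is scalar, we may assume that $D=1$. We take
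\[
d=\eta_2^5,\qquad n=\prod_{j=1}^3(\eta_2^2-j\eta_1),\qquad\kappa=2 .
\]
Since $n(e^a\eta)=e^{3a}\prod_j(e^a\eta_2^2-j\eta_1)$, the claims hold with $\varepsilon=\log\frac32$, $\eta^0=(1,1)$ and $a_2=\log3$.

If $D$ is not scalar, the flow $e^{aD}$ acts on the projective line, with coordinate $x=\eta_1/\eta_2$, by
\[
\dot x=D_{12}+(D_{11}-D_{22})x-D_{21}x^2 .
\]
This polynomial is nonzero. Changing the sign of $A$ if necessary, we find $c_1<c_2<c_3$ such that it is positive on $[c_1,c_3]$. We take
\[
d=\eta_1^2+\eta_2^2,\qquad n=\prod_{j=1}^3(\eta_1-c_j\eta_2),\qquad\kappa=1 .
\]
The zeros in (i) are the times at which a trajectory passes through one of the $c_j$. None of these three points is stationary, so (i) holds, and (ii) is clear. For (iii), let $\eta^0=(c_1,1)$ and let $a_2$ be the first positive time at which $x$ reaches $c_3$. For $0\le a\le a_2$ the coordinate $\eta_2$ stays positive, so $b$ is a positive multiple of $\prod_j(x-c_j)$. This product has positive derivative at $c_1$ and at $c_3$.
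\end{proof}

\begin{prop}\label{prop:solvable}
With these choices, the following hold on $S_D$.
\begin{enumerate}[\upshape(1)]
\item $LA$ is bounded below near $e$.
\item $L$ has a quasimode in every neighbourhood of $e$.
\item $LA$ has a quasimode.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I=(-\varepsilon/2,\varepsilon/2)$ and $\varphi\in C_c^\infty(I\times\{|v|<1\})$. We apply Lemma~\ref{lem:ode}(2) to the Fourier transform of $\varphi$ in $v$. By \eqref{eq:Lfourier}, property (i) and Plancherel's theorem, $\|d(-i\partial_v)\varphi\|\le C\|LA\varphi\|$. Up to a constant, $d(-i\partial_v)$ is the Laplacian in $v$ or $\partial_{v_2}^5$. Poincar\'e's inequality thus gives $\|\varphi\|\le C\|d(-i\partial_v)\varphi\|$, which proves (1).

\emph{The two peaks.} Put $\beta(a,\theta)=b(e^{aD}\theta)$. For $\theta$ near $\eta^0$, this function has simple zeros $a_j(\theta)$ near $a_j$, for $j=1,2$, depending smoothly on $\theta$. Let
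\[
S_j(a,\theta)=\int_{a_j(\theta)}^a\beta(s,\theta)\,ds .
\]
Choose small disjoint intervals $I_j$ around $a_j$, and nonnegative functions $\chi_j\in C_c^\infty(I_j)$ equal to one near $a_j$. Choose a nonnegative $\psi\in C_c^\infty(\R^2)$ with $\psi(\eta^0)>0$. We take its support so small that $\chi_j=1$ on a neighbourhood of $a_j(\supp\psi)$, and that on $I_j\times\supp\psi$
\[
c\,|a-a_j(\theta)|^2\le S_j\le C|a-a_j(\theta)|^2,\qquad|\nabla S_j|\le C|a-a_j(\theta)| .
\]
This is possible by (iii). Let $w_j=\chi_je^{-\lambda S_j}$. Since $\lambda|\nabla S_j|\le C\lambda^{1/2}(\lambda S_j)^{1/2}$, the chain rule gives
\begin{equation}\label{eq:peak}
|\partial_{a,\theta}^\gamma w_j|\le C_\gamma\,\lambda^{|\gamma|/2}e^{-\lambda S_j/2}.
\end{equation}
Moreover, $(\partial_a+\lambda\beta)w_j=\chi_j'e^{-\lambda S_j}$ is exponentially small in $\lambda$, with all its derivatives.

\emph{Passing to the group.} Call a family $F_\lambda(a,\theta)$ an \emph{amplitude} if it vanishes for $a$ outside a fixed compact interval and if, for some $N$ and all $\gamma$, it satisfies $|\partial^\gamma F_\lambda|\le C_\gamma\lambda^{N+|\gamma|/2}$ for $\theta\in\supp\psi$. Fix $\omega\in C_c^\infty(\R^2)$ equal to one near $0$, and consider the moderate family
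\[
u[F](a,v)=\omega(v)\int e^{i\tau_\lambda(\theta)\cdot v}F_\lambda(a,\theta)\psi(\theta)\,d\theta .
\]
The gradient of the phase in $\theta$ has length at least $\lambda|v|$. Away from $v=0$, each integration by parts therefore gains a factor $\lambda^{-1/2}$. Hence all terms in which a derivative falls on $\omega$ are negligible. By \eqref{eq:Lfourier} and (ii), we have $Au[F]=u[\partial_aF]$ and, up to a negligible family,
\[
Lu[F]=u\big[d(\tau_\lambda e^{aD}\theta)\,(\partial_a+\lambda\beta)F\big].
\]

In particular, $Lu[w_1]$ is negligible. Since $S_1(0,\theta)\le C|\theta-\eta^0|^2$, we have $u[w_1](0,0)\ge c\lambda^{-1}$. So $u[w_1]$ is a quasimode of $L$. Its support lies in $I_1\times\supp\omega$, which can be made arbitrarily small. This proves (2).

\emph{Cancelling the peaks.} Let $m_j(\theta)=\int w_j\,da$. Then $m_j\ge c\lambda^{-1/2}$, and \eqref{eq:peak} gives $|\partial^\gamma m_j|\le C_\gamma\lambda^{(|\gamma|-1)/2}$. Hence $w_j/m_j$ is an amplitude with integral one in $a$, and
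\[
F_\lambda(a,\theta)=\int_{-\infty}^a\Big(\frac{w_1(s,\theta)}{m_1(\theta)}-\frac{w_2(s,\theta)}{m_2(\theta)}\Big)ds
\]
is again an amplitude. The function $(\partial_a+\lambda\beta)\partial_aF$ is exponentially small with all its derivatives, so $LAu[F]$ is negligible. For $a$ between $I_1$ and $I_2$ we have $F=1$, and thus $u[F](a,0)=\int\psi>0$. This proves (3).
\end{proof}

\subsection{The simple case}

Here the peaks come from the classical construction for Lewy's operator (see \cite[Chapter~VI]{Hor63} and \cite[\S2]{Mul99}), which we recall.

\begin{lemma}\label{lem:lewy}
Let $H$ be a Lie group whose Lie algebra has a basis $X,Y,[X,Y]$. In every neighbourhood of $e$, the operator $L=X+iY$ has a quasimode $(v_\lambda)$ with $v_\lambda(e)=1$.
\end{lemma}

\begin{proof}
The analytic vector field $L$ has two analytic first integrals $z,w$ near $e$, vanishing at $e$, whose differentials span the annihilator of $L$. We can arrange that $dw(e)$ is a real covector annihilating $X$ and $Y$. Then $\re z$, $\im z$ and $t=\re w$ are coordinates, and
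\[
\phi:=\im w=c|z|^2+\re(\alpha z^2+\beta zt)+\gamma t^2+O\big((|z|+|t|)^3\big)
\]
with $c,\gamma\in\R$. The field $L$ is a nonvanishing multiple of $L_0=\partial_{\bar z}-i\phi_{\bar z}(1+i\phi_t)^{-1}\partial_t$, and $[L_0,\overline{L_0}]=2ic\,\partial_t$ at $e$. The hypothesis therefore gives $c\ne0$. The function
\[
h=w^2-\operatorname{sgn}(c)\,(iw+\alpha z^2+\beta zw+\gamma w^2)
\]
satisfies $Lh=0$ and $\re h=|c||z|^2+t^2+O((|z|+|t|)^3)$. We take $v_\lambda=\chi e^{-\lambda h}$, where $\chi$ has small support and equals one near $e$.
\end{proof}

The lemma applies to $\mathfrak{su}(2)$ and to $\mathfrak{sl}_2(\R)$. In the latter we take $X=\frac12\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, $Y=\frac12\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $T=[X,Y]$, so that $[X,T]=-Y$ and $[Y,T]=-X$.

\begin{prop}\label{prop:simple}
On the universal cover of $\mathrm{SL}_2(\R)$, the operator $Q=(X+iY)X$ is bounded below near $e$ and has a quasimode.
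\end{prop}

\begin{proof}
The operators $\widetilde Y=iY$ and $\widetilde T=-iT$ are symmetric, $X$ is skew-symmetric, and
\[
[X,\widetilde Y]=-\widetilde T,\qquad[X,\widetilde T]=\widetilde Y,\qquad[\widetilde T,\widetilde Y]=X .
\]
For a test function $\varphi$ and $w=X\varphi$, integration by parts gives
\begin{align*}
\|Q\varphi\|^2&=\|Xw\|^2+\|Yw\|^2+\langle\widetilde Tw,w\rangle,\\
\re\langle Xw,\widetilde T\varphi\rangle&=-\langle\widetilde Tw,w\rangle-\re\langle w,\widetilde Y\varphi\rangle,\\
\re\langle\widetilde Yw,\widetilde T\varphi\rangle&=\tfrac12\big(\|T\varphi\|^2-\|Y\varphi\|^2-\|w\|^2\big).
\end{align*}
For the last line, we use $\widetilde YX=X\widetilde Y+\widetilde T$ to get $\langle\widetilde Yw,\widetilde T\varphi\rangle=\|T\varphi\|^2-\|Y\varphi\|^2-\langle\widetilde Y\varphi,\widetilde Tw\rangle$, and then $\langle\widetilde Y\varphi,\widetilde Tw\rangle=\langle\widetilde T\varphi,\widetilde Yw\rangle+\|w\|^2$. With $L=X+iY$, the sum of the three lines is
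\[
\|Q\varphi\|^2+\re\langle Q\varphi,\widetilde T\varphi\rangle+\tfrac12\|L\varphi\|^2=\|X^2\varphi\|^2+\|YX\varphi\|^2+\tfrac12\|T\varphi\|^2 .
\]

Let $a$ be a real function near $e$ with $Xa=1$ and $a(e)=0$, and let $\Omega$ be a neighbourhood of $e$ on which $|a|\le\frac14$. For $f\in C_c^\infty(\Omega)$, the identity $\|f\|^2=-2\re\langle af,Xf\rangle$ gives $\|f\|\le\frac12\|Xf\|$. Now let $\varphi\in C_c^\infty(\Omega)$. Since $XL=Q-\widetilde T$, we have
\[
\tfrac12\|L\varphi\|^2\le\tfrac14\|Q\varphi\|^2+\tfrac14\|T\varphi\|^2,\qquad\text{while}\qquad|\langle Q\varphi,\widetilde T\varphi\rangle|\le\|Q\varphi\|^2+\tfrac14\|T\varphi\|^2 .
\]
Hence $\|X^2\varphi\|\le\frac32\|Q\varphi\|$, and so $\|\varphi\|\le\frac38\|Q\varphi\|$.

The element $\zeta=\exp(2\pi X)$ is central and different from $e$. Take $(v_\lambda)$ as in Lemma~\ref{lem:lewy}, supported away from $\zeta$, and put
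\[
\varphi_\lambda(g)=\int_0^{2\pi}v_\lambda(g\exp sX)\,ds .
\]
This family is moderate and supported in a fixed compact set, and $X\varphi_\lambda(g)=v_\lambda(\zeta g)-v_\lambda(g)$. Since $L$ is left-invariant, $Q\varphi_\lambda$ is negligible. As $X\varphi_\lambda(e)=-1$, the family itself is not.
\end{proof}

\section{The classification}\label{sec:class}

It remains to assemble the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
An abelian group is locally isomorphic to $\R^n$, so the classical theorem applies to it. The group $\Aff$ is covered by Theorem~\ref{thm:aff}. Any other $G$ is non-abelian of dimension at least three, so it has a connected Lie subgroup $H$ whose Lie algebra is one of those in Lemma~\ref{lem:subalgebra}. By Proposition~\ref{prop:solvable}(2) or Lemma~\ref{lem:lewy}, some nonzero $L\in U(\h)$ has quasimodes in every neighbourhood of $e$ in $H$. Indeed, this property only depends on $H$ up to local isomorphism. By Lemmas~\ref{lem:subgroup} and~\ref{lem:criteria}, $L^t$ is not locally solvable on $G$.
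\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Condition (a) implies (b), (c) and (d). For $\R^n$ this is the theorem of Ehrenpreis, Malgrange and Palamodov (see \cite{Pal70}), and for $\Aff$ it is Theorem~\ref{thm:aff}. Next, (d) implies (c), because injective modules over a domain are divisible. Each of (b) and (c) makes every nonzero operator solvable on $G$ itself, and hence implies (e).

Assume (e). Suppose that $G$ contains a circle subgroup, with generator $X$. Averaging a nonnegative bump function over right translations by this circle gives a nonzero $\varphi\in C_c^\infty(G)$ with $X\varphi=0$. The constant family $\varphi$ is a quasimode, so $X$ is not semiglobally solvable. But a nonvanishing real vector field is locally solvable. Hence $G$ contains no circle.

A connected Lie group is homotopy equivalent to a maximal compact subgroup, and the latter contains a circle unless it is trivial. So all connected Lie subgroups of $G$ are simply connected, and none has Lie algebra $\mathfrak{su}(2)$. In particular, if $G$ is abelian, then $G\cong\R^n$. If $G$ were neither abelian nor isomorphic to $\Aff$, then by Lemma~\ref{lem:subalgebra} it would contain some $S_D$ with $D\neq0$ or the universal cover of $\mathrm{SL}_2(\R)$. Proposition~\ref{prop:solvable} or~\ref{prop:simple}, together with Lemma~\ref{lem:subgroup}, would then give $Q\in U(\g)$ which is bounded below near $e$ and has a quasimode. By Lemma~\ref{lem:criteria}, $Q^t$ would be locally but not semiglobally solvable, contrary to (e).
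\end{proof}

\section{Examples}\label{sec:examples}

We finish with two groups on which the operators are easily written down.

\subsection{The Heisenberg group}

This is $S_D$ for $D=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, with $X=\partial_a$, $Y=\partial_{v_1}+a\partial_{v_2}$ and $T=\partial_{v_2}$. Here the two peaks can be supplied by two commuting Lewy operators, and we can see exactly at which size solvability is lost.

\begin{prop}\label{prop:heis}
The operator $P=X((X+iY)^2+T^2)$ is solvable on the slab $\{|a|<1\}$. It is not solvable on any open set containing the segment $\{(a,0,0)\mid|a|\le1\}$.
\end{prop}

\begin{proof}
We have $P^t=-L_+L_-X$, where the operators $L_\pm=X+iY\pm iT$ commute. After Fourier transform in $v$, they become $\partial_a+b_\pm$ with $b_\pm(a)=-\eta_1-(a\pm1)\eta_2$. For $\eta_2\ne0$, each of $b_\pm$ has exactly one zero, and these two zeros are at distance $2$. So one of the two functions does not vanish on $(-1,1)$. We write the corresponding factor on the left and apply both parts of Lemma~\ref{lem:ode}. By Plancherel's theorem, $\|\varphi\|\le16\|P^t\varphi\|$ for all test functions on the slab.

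Let $R_sf(g)=f(g\exp sX)$ and $L=X+iY$. Since $\operatorname{Ad}(\exp(-sX))Y=Y-sT$, we have $L_\pm R_{\pm1}=R_{\pm1}L$. With $(v_\lambda)$ as in Lemma~\ref{lem:lewy}, put $\varphi_\lambda=\int_{-1}^1R_sv_\lambda\,ds$. Then $X\varphi_\lambda=R_1v_\lambda-R_{-1}v_\lambda$, and
\[
L_+L_-X\varphi_\lambda=L_-R_1Lv_\lambda-L_+R_{-1}Lv_\lambda
\]
is negligible. If the support of $v_\lambda$ is small, then $X\varphi_\lambda(\exp(-X))=1$, and $\varphi_\lambda$ is supported as close to the segment as we wish. Both claims now follow from Lemma~\ref{lem:criteria}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heis}]
Let $H$ be the connected subgroup with Lie algebra spanned by $X,Y,T$. The estimate above holds near $e$ in $H$. The construction of the quasimode only uses that $\exp(-2X)\ne e$, which is true in $H$ because $\operatorname{Ad}(\exp(-2X))\ne1$. We conclude by Lemmas~\ref{lem:subgroup} and~\ref{lem:criteria}.
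\end{proof}

\subsection{Dilations and translations}

On $\Dil_k$ with $k\ge2$, let $A=y\partial_y$ and $B_j=y\partial_{x_j}$. Up to sign, the transpose of the operator \eqref{eq:L} is
\[
P=iAB_2^5+(B_2^2+iB_1)(B_2^2+2iB_1)(B_2^2+3iB_1).
\]
By Proposition~\ref{prop:solvable} and Lemmas~\ref{lem:subgroup} and~\ref{lem:criteria}, $P$ is not locally solvable, while $AP$ is locally but not semiglobally solvable.

As on $\Aff$, the principal symbol $p$ of any left-invariant operator on $\Dil_k$ is a power of $y$ times a polynomial with constant coefficients. Hence $\{p,\bar p\}$ vanishes wherever $p$ does, and H\"ormander's bracket condition cannot tell these groups apart. The obstruction for $k\geq2$ sits at frequencies with $\eta_1$ comparable to $\eta_2^2$, a regime which has no counterpart for $k=1$.

\begin{thebibliography}{MPR99}

\bibitem[Bj\"o79]{Bjo79} J.-E. Bj\"ork, \emph{Rings of differential operators}, North-Holland, 1979.

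\bibitem[Bat88]{Bat88} F. Battesti, R\'esolubilit\'e globale d'op\'erateurs diff\'erentiels invariants sur certains groupes de Lie, \emph{J. Funct. Anal.} 77 (1988), 261--308.

\bibitem[CR71]{CR71} A. Cerezo and F. Rouvi\`ere, R\'esolubilit\'e locale d'un op\'erateur diff\'erentiel invariant du premier ordre, \emph{Ann. Sci. \'Ec. Norm. Sup.} (4) 4 (1971), 21--30.

\bibitem[CR72]{CR72} A. Cerezo and F. Rouvi\`ere, Sur certains op\'erateurs diff\'erentiels invariants du groupe hyperbolique, \emph{Ann. Sci. \'Ec. Norm. Sup.} (4) 5 (1972), 581--597.

\bibitem[CR73]{CR73} A. Cerezo and F. Rouvi\`ere, Op\'erateurs diff\'erentiels invariants sur un groupe de Lie, \emph{S\'eminaire Goulaouic--Schwartz} 1972--1973, exp.~10.

\bibitem[Cor83]{Cor83} L. Corwin, Criteria for solvability of left invariant operators on nilpotent Lie groups, \emph{Trans. Amer. Math. Soc.} 280 (1983), 53--72.

\bibitem[DW79]{DW79} M. Duflo and D. Wigner, Convexit\'e pour les op\'erateurs diff\'erentiels invariants sur les groupes de Lie, \emph{Math. Z.} 167 (1979), 61--80.

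\bibitem[Ehr54]{Ehr54} L. Ehrenpreis, Solution of some problems of division I, \emph{Amer. J. Math.} 76 (1954), 883--903.

\bibitem[Hel75]{Hel75} S. Helgason, Solvability of invariant differential operators on homogeneous manifolds, C.I.M.E. lectures, 1975.

\bibitem[H\"or63]{Hor63} L. H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.

\bibitem[H\"or83]{Hor83} L. H\"ormander, \emph{The analysis of linear partial differential operators I, II}, Springer, 1983.

\bibitem[Lew57]{Lew57} H. Lewy, An example of a smooth linear partial differential equation without solution, \emph{Ann. of Math.} 66 (1957), 155--158.

\bibitem[Mal56]{Mal56} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, \emph{Ann. Inst. Fourier} 6 (1956), 271--355.

\bibitem[M\"ul94]{Mul94} D. M\"uller, A homogeneous, globally solvable differential operator on a nilpotent Lie group which has no tempered fundamental solution, \emph{Proc. Amer. Math. Soc.} 121 (1994), 307--310.

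\bibitem[M\"ul99]{Mul99} D. M\"uller, Analysis of invariant PDO's on the Heisenberg group, ICMS lectures, Edinburgh, 1999, arXiv:1408.2634.

\bibitem[MPR99]{MPR99} D. M\"uller, M. Peloso and F. Ricci, On local solvability for complex coefficient differential operators on the Heisenberg group, \emph{J. Reine Angew. Math.} 513 (1999), 181--234.

\bibitem[Ohr90]{Ohr90} P. Ohring, Solvability of invariant differential operators on metabelian groups, \emph{Pacific J. Math.} 142 (1990), no.~1.

\bibitem[Pal70]{Pal70} V. P. Palamodov, \emph{Linear differential operators with constant coefficients}, Springer, 1970.

\bibitem[PS03]{PS03} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem[Tr\`e67]{Tre67} F. Tr\`eves, \emph{Topological vector spaces, distributions and kernels}, Academic Press, 1967.

\bibitem[Was65]{Was65} W. Wasow, \emph{Asymptotic expansions for ordinary differential equations}, Interscience, 1965.

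\end{thebibliography}

\end{document}
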